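\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[A geometric inequality and $H^3$ regularity]
{A geometric inequality and optimal $H^3$ regularity for stable solutions
of semilinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider stable solutions of $-\Delta u=f(u)$, with $f$ positive,
nondecreasing and convex. We establish a Poincar\'e-type formula for their
Hessian, and we deduce that in every dimension their interior $H^3$ norm is
controlled by their $L^1$ norm, independently of~$f$. No such bound holds in
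$W^{3,p}$ for $p>2$. As a consequence, extremal solutions of Gelfand-type
problems are in $H^3_{loc}$, and their singular set has codimension larger than
six. In the critical dimension ten, the singular set has Hausdorff dimension zero.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the stable solutions of
\begin{equation}\label{eq}
-\Delta u=f(u),
\end{equation}
and in particular those of the Gelfand-type problem
\begin{equation}\label{gelf}
\left\{\begin{array}{ll}
-\Delta u=\lambda f(u) & \mbox{in }\Omega,\\
u=0 & \mbox{on }\partial\Omega.
\end{array}\right.
\end{equation}
In~\eqref{gelf}, the domain $\Omega\subset\R^n$ is smooth and bounded, and
\begin{equation}\label{hyp}
f\in C^1([0,\infty))\mbox{ is positive, nondecreasing, convex, and }
\lim_{t\to\infty}\frac{f(t)}t=\infty .
\end{equation}
It is classical (see~\cite{Br,Du}) that there is $\lambda^*\in(0,\infty)$ such
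that~\eqref{gelf} has a minimal classical solution $u_\lambda$ for
$0<\lambda<\lambda^*$, and no classical solution for $\lambda>\lambda^*$. As
$\lambda\uparrow\lambda^*$, the functions $u_\lambda$ increase to a weak solution
$u^*\in L^1(\Omega)$, called the \emph{extremal solution}. We denote by $\Sigma$
its \emph{singular set}, that is, the set of the points of $\Omega$ near which
$u^*$ is not bounded. Away from this closed set, $u^*$ is a classical solution.

Problems raised in~\cite{Br,BV} led to a long series of works on the regularity
of~$u^*$. After the results of~\cite{CR,Ne,Ca,Vi}, it was proved in~\cite{CFRS}
that $u^*$ is bounded when $n\le9$. For nonlinearities which change sign, we refer
to the recent paper~\cite{HZZ}. The threshold is sharp: if $n\ge10$ and $x'\in\R^{10}$
collects ten of the variables, then $-2\log|x'|$ is a stable solution of
$-\Delta u=16e^u$, and it is singular on a set of dimension $n-10$. Two questions
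then remain in high dimensions.

The first one is how many derivatives of $u^*$ are square integrable, for all $n$
and all $f$. In~\cite{BV} it was asked whether $u^*\in H^1$. This was confirmed
in~\cite{CFRS}, where the authors obtained $u^*\in W^{1,2+\gamma}$ for a small
$\gamma>0$, and sharp Morrey and BMO bounds were then found in~\cite{PZZ}. When
$\Omega$ is a ball, much more is known: it was shown in~\cite{CC} that $u^*\in H^3$
in every dimension. That proof relies on the radial symmetry and, to our knowledge,
the corresponding statement has remained open in general domains.

The second question is the size of~$\Sigma$. For the exponential nonlinearity, the
bound $n-10$ on its dimension is proved in~\cite{Wa}, by means of a monotonicity
formula that has no known counterpart for a general~$f$. For convex nonlinearities,
the recent paper~\cite{FF} contains an $\eps$-regularity theorem, together with
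dimension bounds that come from testing the stability with nonlinear functions of~$u$.

\bigskip

Here we settle the first question in the interior of the domain, in every dimension,
and the second one in dimension ten. In higher dimensions we bound the dimension
of $\Sigma$ independently of~$f$.

Our starting point is the method used in~\cite{DP} for fractional elliptic systems,
which goes back to~\cite{SZ,FSV}. One tests the stability with the modulus of the
gradient and compares with the differentiated equations. What is left is a geometric
quantity, plus a coupling term with a sign, and a logarithmic cutoff concludes the
argument. We apply this scheme to the system solved by the \emph{second} derivatives
of~$u$, in which the convexity of $f$ provides the sign. Convex functions of the
Hessian were used as subsolutions in~\cite{JS}, for a free boundary problem.

In this way one controls how the Hessian turns, but not how its length changes where
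it has rank one. To recover this last piece, we estimate the capacity of the superlevel
sets of $u$ by the mean curvature of their boundaries. Related ideas appear in~\cite{BM}
and in~\cite{Ca}, where the Michael--Simon inequality is applied to the level sets.
The logarithmic cutoff is then taken in the scale invariant quantity
$f'(u)|\nabla u|^2/|D^2u|^2$, instead of the distance from the origin.

\bigskip

The a priori estimates are stated for the following class of solutions.

\begin{defn}\label{adm}
A function $u\in C^\infty(U)$ is an \emph{admissible solution} in the open set
$U\subseteq\R^n$ if it solves~\eqref{eq} for some $f\in C^\infty(\R)$ with $f>0$,
$f'\ge0$, $f''\ge0$, and it is \emph{stable}, that is
\begin{equation}\label{stab}
Q(\xi):=\int_U|\nabla\xi|^2-f'(u)\,\xi^2\ \ge0
\end{equation}
for any $\xi\in H^1(U)$ with compact support in $U$.
\end{defn}

This class is preserved by translations, dilations, the maps $u\mapsto au+b$ with
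$a>0$, and the addition of dummy variables. Norms of tensors are Euclidean and, unless
otherwise stated, $C$ denotes a constant that depends only on~$n$.

We begin with the Poincar\'e-type formula.

\begin{theorem}\label{T1}
Let $n\ge3$ and let $u$ be an admissible solution in $B_2$.

Then,
\begin{equation}\label{poinc}
\int|D^3u|^2\eta^2\le C\int|D^2u|^2|\nabla\eta|^2
\end{equation}
for any Lipschitz function $\eta$ with compact support in $B_1$.
\end{theorem}

From it we obtain the optimal Sobolev estimate.

\begin{theorem}\label{T2}
Let $u$ be an admissible solution in $B_1\subset\R^n$.

Then,
\begin{equation}\label{H3}
\|u\|_{H^3(B_{1/2})}\le C\|u\|_{L^1(B_1)}.
\end{equation}
If $n\ge3$, there is also $\delta=\delta(n)\in(0,2/(n-2)]$ such that
\begin{equation}\label{gain}
\big\||D^2u|^{1+\delta}\big\|_{H^1(B_{1/2})}\le C\|u\|_{L^1(B_1)}^{1+\delta}.
\end{equation}
Moreover, for any $n\ge2$ and $p>2$, estimate~\eqref{H3} is false if $H^3$ is
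replaced by $W^{3,p}$.
\end{theorem}

\begin{corollary}\label{cor}
Assume~\eqref{hyp}. Then $u^*\in H^3_{loc}(\Omega)$, in every dimension.
\end{corollary}

Our last two results concern the singular set. We write $\dim$ for the Hausdorff dimension.

\begin{theorem}\label{T3}
Assume~\eqref{hyp}, let $n\ge10$ and let $\delta$ be as in Theorem~\ref{T2}.

Then, $\dim\Sigma\le n-6-4\delta$.
\end{theorem}

\begin{theorem}\label{T4}
Assume~\eqref{hyp} and let $n=10$.

Then, $\Sigma$ is either empty or of Hausdorff dimension zero.
\end{theorem}

Theorem~\ref{T4} is sharp, since $\Sigma=\{0\}$ for $f(t)=e^t$ in the unit ball
of~$\R^{10}$. For $n\ge11$, the example above suggests the bound $n-10$.
Theorem~\ref{T3} falls short of it, and we leave this point open.

\section{Approximation of the extremal solution}

The following lemma reduces the study of $u^*$ to that of admissible solutions.

\begin{lemma}\label{approx}
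Assume~\eqref{hyp}. There are admissible solutions $u_k$ in $\Omega$, with
nonlinearities $f_k$, such that $u_k\to u^*$ in $L^1(\Omega)$ and
$f_k'\le\lambda^*f'$ on $[0,\infty)$.
\end{lemma}

\begin{proof}
We set $f(t):=f(0)$ for $t<0$ and $f^\eps(t):=\int f(t-\eps s)\varrho(s)\,ds$, where
$\varrho$ is a smooth probability density supported in $[0,1]$. Then $f^\eps$ is smooth,
positive, nondecreasing and convex, $(f^\eps)'\le f'$ on $[0,\infty)$, and
$f^\eps\uparrow f$ as $\eps\downarrow0$.

For $\lambda<\lambda^*$, the function $u_\lambda$ is a supersolution of~\eqref{gelf}
with $f^\eps$ in place of~$f$. Thus, monotone iteration gives a minimal solution
$v_\lambda^\eps\le u_\lambda$ of that problem. If $\lambda<\lambda'<\lambda^*$, the
difference $z:=v^\eps_{\lambda'}-v^\eps_\lambda$ is positive in $\Omega$ and, by
convexity, $-\Delta z\ge\lambda(f^\eps)'(v^\eps_\lambda)z$. Testing with $\xi^2/z$,
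we see that $v^\eps_\lambda$ is stable.

As $\eps\downarrow0$, the functions $v^\eps_\lambda$ increase to a solution
of~\eqref{gelf} which lies below $u_\lambda$, and hence to $u_\lambda$. A diagonal
sequence has the required properties.
\end{proof}

\section{Some useful lemmas}

In this section and in the next one, $n\ge3$, $u$ is an admissible solution in $B_2$,
and $\eta\in C_c^\infty(B_1)$ is nonnegative. We use the notation
$$
g:=f(u),\quad V:=f'(u),\quad q:=|\nabla u|,\quad \mu:=f''(u)q^2,\quad
S:=-D^2u,\quad N:=|S|.
$$
Since $0<g=\tr S\le\sqrt n\,N$, the functions $N$ and $\hat S:=S/N$ are smooth. We set
$$
\A^2:=|\nabla S|^2-|\nabla N|^2=N^2|\nabla\hat S|^2 .
$$
On $\{q>0\}$ we write $\nu:=\nabla u/q$ and $\Pi:=\mathrm{Id}-\nu\otimes\nu$, and
$H:=\dv\nu$ denotes the mean curvature of the level sets. We have
\begin{equation}\label{qH}
qH=-\tr(\Pi S),\qquad\mbox{and so}\qquad q|H|\le\sqrt n\,N .
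\end{equation}
We put $qH:=0$ on $\{q=0\}$. By differentiating~\eqref{eq} twice, we get
\begin{equation}\label{syst}
\Delta S+VS=f''(u)\,\nabla u\otimes\nabla u,\qquad \Delta g+Vg=\mu\ge0 .
\end{equation}

The first lemma is the second order counterpart of the geometric formula of~\cite{SZ,DP}.

\begin{lemma}\label{L1}
We have
$$
\int(\A^2+N\mu)\,\eta^2\le C\int N^2|\nabla\eta|^2 .
$$
\end{lemma}

\begin{proof}
By~\eqref{syst},
$$
\Delta N+VN=\frac{\A^2}N+f''(u)\,\hat S\nabla u\cdot\nabla u\ge\frac{\A^2}N-\mu .
$$
Therefore $w:=N+2g$ satisfies $\Delta w+Vw\ge\A^2/N+\mu$, and $N\le w\le CN$.
An integration by parts gives
$$
0\le Q(w\eta)=\int w^2|\nabla\eta|^2-\int w(\Delta w+Vw)\eta^2,
$$
and the claim follows.
\end{proof}

Next we exploit the symmetry of the third derivatives.

\begin{lemma}\label{L2}
We have
\begin{equation}\label{alg}
|\nabla S|^2\le C\big(|\nabla g|^2+\A^2\big)\qquad\mbox{and}\qquad Vq^2|H|\le CN\A .
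\end{equation}
\end{lemma}

\begin{proof}
We write $\partial_kS_{ij}=N_k\hat S_{ij}+E_{ijk}$, where $N_k:=\partial_kN$ and
$|E|=\A$. The left-hand side is symmetric in $i,j,k$. Hence the tensor
$$
R_{ijk}:=N_k\hat S_{ij}-N_j\hat S_{ik}=E_{ikj}-E_{ijk}
$$
has norm at most $2\A$. On the other hand, $|R|^2=2|\nabla N|^2-2|\hat S\nabla N|^2$.
Taking two different traces, we also find
\begin{equation}\label{traces}
\big|\nabla g-\hat S\nabla N\big|\le C\A,\qquad
\big|\nabla g-(\tr\hat S)\nabla N\big|\le C\A .
\end{equation}
The first of these inequalities gives $|\nabla N|\le|\nabla g|+C\A$, which implies the
first claim.

By the second inequality in~\eqref{traces} and the bound on $R$, the tensor
$g_k\hat S_{ij}-g_j\hat S_{ik}$ has norm at most $C\A$. Since $\nabla g=Vq\nu$, its
contraction with $\Pi_{ij}\nu_k$ equals $Vq\tr(\Pi\hat S)$. By~\eqref{qH}, this is
$-Vq^2H/N$, and the second claim is proved.
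\end{proof}

The last lemma is where the level sets enter.

\begin{lemma}\label{L3}
We have
$$
\int Vg^2\eta^2\le C\int\Big(Vgq|H|\,\eta^2+g|\nabla g|\,\eta|\nabla\eta|
+g^2|\nabla\eta|^2\Big).
$$
\end{lemma}

\begin{proof}
Let $t>0$ be a regular value of $g$, and set $E:=\{g>t\}$ and $M:=\{g=t\}$. On $M$ we
have $V\nabla u\ne0$, so $M$ is a smooth hypersurface of $B_2$ with mean curvature $H$.
We first prove that, for any $h\in C_c^\infty(B_1)$ with $0\le h\le1$,
\begin{equation}\label{cap}
\int_EVh^2\le C\int_E|\nabla h|^2+C\int_M\big(h|H|+|\nabla h|\big).
\end{equation}

Let $m$ be the measure on $M$ with density $h|H|+|\nabla h|$. As in~\cite{MS}, we fix
$x\in M$ and $\rho>0$, and we consider the vector field
$$
X(z):=\frac{z-x}{\max\{|z-x|,\rho\}^{n-1}} .
$$
Its tangential divergence on $M$ equals $(n-1)\rho^{1-n}$ in $B_\rho(x)$, and it is
nonnegative outside. Moreover, $|X(z)|\le|z-x|^{2-n}$. We apply the tangential
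divergence theorem to $hX$ and let $\rho\to0$. This gives $h\le P$ on $M$, where
$$
P(x):=C\int|z-x|^{2-n}\,dm(z).
$$

The single layer potential $P$ is continuous, vanishes at infinity, and has finite
Dirichlet energy. Its truncation $P_1:=\min\{P,1\}$ satisfies
\begin{equation}\label{P1}
\int_{\R^n}|\nabla P_1|^2=\int_{\R^n}\nabla P\cdot\nabla P_1=C\int P_1\,dm\le C\,m(\R^n).
\end{equation}
We use~\eqref{stab} with $P_1$ multiplied by a cutoff function supported in $B_2$.
By the Sobolev inequality and~\eqref{P1}, we obtain $\int_{B_1}VP_1^2\le C\,m(\R^n)$.

Furthermore, $(h-P_1)_+$ is continuous, has compact support in $B_1$, and vanishes on
$M$. Hence $(h-P_1)_+\mathbf 1_E$ can also be used in~\eqref{stab}, and
$$
\int_EV(h-P_1)_+^2\le2\int_E|\nabla h|^2+2\int_{\R^n}|\nabla P_1|^2 .
$$
Since $h\le P_1+(h-P_1)_+$, estimate~\eqref{cap} follows.

Now we use a dyadic truncation in the spirit of~\cite{Ma}. Let $\Theta:\R\to[0,1]$ be
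smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. The functions
$h_j:=\Theta(2^{-j}\eta)$, for $j\in\mathbb Z$, satisfy
$$
\frac{\eta^2}4\le\sum_j4^jh_j^2\le\sum_j4^jh_j\le C\eta^2,
$$
$$
\sum_j4^j|\nabla h_j|\le C\eta|\nabla\eta|,\qquad
\sum_j4^j|\nabla h_j|^2\le C|\nabla\eta|^2 .
$$
Thus, we deduce from~\eqref{cap} that
$$
\int_{\{g>t\}}V\eta^2\le C\int_{\{g>t\}}|\nabla\eta|^2
+C\int_{\{g=t\}}\big(|H|\eta^2+\eta|\nabla\eta|\big).
$$
By Sard's theorem, this holds for almost every $t>0$. We multiply by $2t$ and integrate
in $t$. The coarea formula and the identity $|\nabla g|=Vq$ complete the proof.
\end{proof}

\section{Stable solutions and proof of Theorem \ref{T1}}

By approximating $|\eta|$, we may suppose that $\eta$ is smooth and nonnegative. We set
$$
\mathcal J:=\int|\nabla S|^2\eta^2,\qquad \mathcal W:=\int VN^2\eta^2,\qquad
\mathcal B:=\int N^2|\nabla\eta|^2 ,
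$$
and we have to show that $\mathcal J\le C\mathcal B$. Taking $\xi=N\eta$
in~\eqref{stab}, we have
\begin{equation}\label{W}
\mathcal W\le2\mathcal J+2\mathcal B .
\end{equation}

We test the inequality $\Delta g+Vg\ge0$ with $g\eta^2$, and we get
$$
\int|\nabla g|^2\eta^2\le2\int Vg^2\eta^2+4\int g^2|\nabla\eta|^2 .
$$
By Lemma~\ref{L3} and Young's inequality, it follows that
$$
\int|\nabla g|^2\eta^2\le C\int Vgq|H|\eta^2+C\mathcal B .
$$
Together with Lemmas~\ref{L1} and~\ref{L2}, this gives
\begin{equation}\label{main}
\mathcal J\le C\int Vgq|H|\,\eta^2+C\mathcal B .
\end{equation}

We split the last integral according to the size of the smooth function
$$
y:=\frac{Vq^2}{N^2}.
$$
Let $\tau\in(0,e^{-2})$, to be chosen later. On $\{y\ge\tau\}$, by~\eqref{alg},
$$
Vgq|H|\le C\frac{N^2\A}{q}=C\frac{\sqrt V\,N\A}{\sqrt y}\le C\tau^{-1/2}\sqrt V\,N\A .
$$
Hence, by Lemma~\ref{L1},
\begin{equation}\label{large}
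\int_{\{y\ge\tau\}}Vgq|H|\,\eta^2\le C\tau^{-1/2}\,\mathcal W^{1/2}\mathcal B^{1/2}.
\end{equation}

To deal with the set $\{y<\tau\}$, we introduce the logarithmic cutoff
$$
\chi(y):=\left\{\begin{array}{ll}
1&\mbox{if }y\le\tau,\\[1mm]
\displaystyle 2\,\frac{\log y}{\log\tau}-1&\mbox{if }\tau\le y\le\sqrt\tau,\\[3mm]
0&\mbox{if }y\ge\sqrt\tau .
\end{array}\right.
$$
Notice that $|y\chi'(y)|\le2/|\log\tau|$, and that on the support of $\chi(y)$
\begin{equation}\label{Vq}
Vq=\sqrt y\,\sqrt V N\le\tau^{1/4}\sqrt VN .
\end{equation}
We use~\eqref{qH} and the identity $Vg=\mu-\dv(V\nabla u)$ to write
\begin{equation}\label{parts}
\begin{split}
\frac1{\sqrt n}\int_{\{y<\tau\}}Vgq|H|\,\eta^2&\le\int VgN\chi(y)\eta^2\\
&=\int N\mu\,\chi(y)\eta^2+\int V\nabla u\cdot\nabla\big(N\chi(y)\eta^2\big).
\end{split}
\end{equation}
The first term on the right is at most $C\mathcal B$, by Lemma~\ref{L1}. In the second
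one, thanks to~\eqref{Vq}, the derivatives that fall on $N$ and on $\eta^2$ contribute
at most
$$
\tau^{1/4}\,\mathcal W^{1/2}\big(\mathcal J^{1/2}+2\mathcal B^{1/2}\big).
$$
For the derivative that falls on $\chi(y)$, we compute
$$
VN\,\nabla u\cdot\nabla y=yN\mu-2V^2\hat S\nabla u\cdot\nabla u-2yV\nabla u\cdot\nabla N .
$$
Since $V^2q^2=yVN^2$, we obtain from this and~\eqref{Vq} that
$$
\big|VN\chi'(y)\nabla u\cdot\nabla y\big|\le
\frac2{|\log\tau|}\Big(N\mu+2VN^2+2\sqrt VN|\nabla S|\Big).
$$
We insert these bounds in~\eqref{parts}. Using Lemma~\ref{L1} and~\eqref{W}, we arrive at
\begin{equation}\label{small}
\int_{\{y<\tau\}}Vgq|H|\,\eta^2\le
C\Big(\tau^{1/4}+\frac1{|\log\tau|}\Big)\mathcal J+C\mathcal B .
\end{equation}

From~\eqref{W}, \eqref{main}, \eqref{large} and~\eqref{small}, we conclude that
$$
\mathcal J\le C\Big(\tau^{1/4}+\frac1{|\log\tau|}\Big)\mathcal J
+C\tau^{-1/2}(\mathcal J+\mathcal B)^{1/2}\mathcal B^{1/2}+C\mathcal B ,
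$$
where $C$ does not depend on~$\tau$. We fix $\tau=\tau(n)$ so small that the first term
on the right is at most $\mathcal J/2$. Then Young's inequality gives
$\mathcal J\le C\mathcal B$, and Theorem~\ref{T1} is proved. \qed

\section{Proof of Theorem \ref{T2}}

By adding dummy variables, we may suppose that $n\ge3$. By scaling and covering, it is
enough to consider solutions that are admissible in $B_2$.

Let $1/2\le r<R\le1$. Theorem~\ref{T1} gives
$$
\|D^3u\|_{L^2(B_r)}\le\frac C{R-r}\|D^2u\|_{L^2(B_R)} .
$$
Moreover, by the Gagliardo--Nirenberg inequality, there is $a=a(n)$ such that
\begin{equation}\label{GN}
\|u\|_{H^2(B_R)}\le\eps\|D^3u\|_{L^2(B_R)}+C\eps^{-a}\|u\|_{L^1(B_R)}
\end{equation}
for any $\eps\in(0,1)$. Choosing $\eps$ comparable to $R-r$, we obtain
$$
\|D^3u\|_{L^2(B_r)}\le\frac12\|D^3u\|_{L^2(B_R)}+\frac C{(R-r)^{a+1}}\|u\|_{L^1(B_1)} .
$$
The usual iteration over a geometric sequence of radii (see~\cite[Lemma 6.1]{Gi})
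removes the first term on the right. Together with~\eqref{GN}, this proves~\eqref{H3}.

To prove~\eqref{gain}, we raise the exponent as in~\cite{SSY}. Let $C_0$ be the constant
in~\eqref{poinc}, and let $\delta:=\min\{1/(2\sqrt{C_0}),\,2/(n-2)\}$. We
apply~\eqref{poinc} with $N^\delta\eta$ in place of~$\eta$:
$$
\int N^{2\delta}|\nabla S|^2\eta^2\le2C_0\delta^2\int N^{2\delta}|\nabla N|^2\eta^2
+2C_0\int N^{2+2\delta}|\nabla\eta|^2 .
$$
The first term on the right can be absorbed, because $2C_0\delta^2\le1/2$. The second
one is controlled by~\eqref{H3} and the Sobolev embedding, since $2+2\delta\le2n/(n-2)$.
This gives~\eqref{gain}.

It remains to show that the exponent $2$ cannot be increased. It suffices to consider
$n=2$, since we can add dummy variables. For small $\eps>0$, let
$$
f(t):=1+\kappa\,e^{t/\eps^2},\qquad\kappa:=|\log\eps|^{-2},
$$
and let $u$ be the radial solution of~\eqref{eq} with $u(0)=0$. Then $u\le0$ and
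$1\le f(u)\le2$, so that
$$
\frac{|x|}2\le|\nabla u|\le|x|,\qquad-\frac{|x|^2}2\le u\le-\frac{|x|^2}4 .
$$
In particular, $f'(u)\le\kappa\eps^{-2}e^{-|x|^2/(4\eps^2)}$. In the plane, any
$\xi\in H^1_0(B_1)$ satisfies
$$
\int_{B_\rho}\xi^2\le C\rho^2(1+|\log\rho|)\int|\nabla\xi|^2\qquad\mbox{for }0<\rho\le1 .
$$
Summing over dyadic annuli, we get
$\int f'(u)\xi^2\le C\kappa|\log\eps|\int|\nabla\xi|^2$. Hence $u$ is admissible in $B_1$
for small $\eps$, and $|u|\le1/2$ there. However,
$|\nabla\Delta u|=f'(u)|\nabla u|\ge\kappa/(C\eps)$ in $B_{2\eps}\setminus B_\eps$, and so
$$
\int_{B_{1/2}}|D^3u|^p\ge C^{-p}\kappa^p\eps^{2-p}\longrightarrow\infty
$$
as $\eps\to0$, if $p>2$. The proof of Theorem~\ref{T2} is complete. \qed

\medskip
Corollary~\ref{cor} follows from~\eqref{H3} and Lemma~\ref{approx}.

\section{The singular set and proof of Theorem \ref{T3}}

We denote by $(u)_{x,r}$ the average of $u$ in $B_r(x)$, and we set
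$$
D_u(x,r):=r^{2-n}\int_{B_r(x)}|\nabla u|^2 .
$$
The center is omitted when it is the origin. By~\eqref{H3}, a sequence of admissible
solutions which is bounded in $L^1$ is precompact in $H^2_{loc}$. Its limits $u$ are
superharmonic, so $(u)_{x,r}$ has a limit in $(-\infty,+\infty]$ as $r\to0$. We denote
this limit by $u(x)$.

The next lemma is an $\eps$-regularity statement of the kind obtained in~\cite{FF}.
We include a proof of the simple version that we need.

\begin{lemma}\label{epsreg}
Let $u_k$ be admissible solutions in a neighborhood of $x_0$, with nonlinearities $f_k$,
which converge to $u$ in $L^1$. Suppose that $u(x_0)<T<\infty$ and that
$\sup_kf_k'(T)<\infty$.

Then, there is a neighborhood of $x_0$ in which $u_k\le T$ for all large $k$.
\end{lemma}

\begin{proof}
We first claim that there are $\theta\in(0,1/4)$ and $\eps_1>0$, depending on $n$, such
that any admissible solution $v$ in $B_1$, with nonlinearity $f$, satisfies
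\begin{equation}\label{decay}
D_v(\theta)\le\frac{D_v(1)}{16}\qquad\mbox{whenever}\qquad\int_{B_{1/2}}f'(v)\le\eps_1 .
\end{equation}
We choose $\theta$ in such a way that
$\theta^{2-n}\int_{B_\theta}|X|^2\le\frac1{32}\int_{B_{1/2}}|X|^2$ for any harmonic vector
field~$X$. If the claim fails, there are admissible solutions $v_j$, with zero average
and with potentials $V_j$, such that
$$
D_{v_j}(1)=1,\qquad D_{v_j}(\theta)>\frac1{16},\qquad\int_{B_{1/2}}V_j\to0 .
$$
By~\eqref{stab} and~\eqref{H3}, the integrals $\int_{B_{1/2}}V_j|\nabla v_j|^2$ are
bounded. Therefore $\Delta\nabla v_j=-V_j\nabla v_j$ tends to zero in $L^1(B_{1/2})$.
Along a subsequence, $\nabla v_j$ converges in $L^2(B_{1/2})$ to a harmonic field, which
contradicts the choice of~$\theta$. This proves~\eqref{decay}.

Now let $v$ be admissible in $B_r(x)$, let $T>(v)_{x,r}$, and suppose that
\begin{equation}\label{ind}
f'(T)\,r^2\le\eps,\qquad D_v(x,r)^{1/2}\le\eps\big(T-(v)_{x,r}\big),
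\end{equation}
where $\eps=\eps(n)$ is small. We test the stability with
$$
\min\left\{1,\frac{(v-(v)_{x,r})_+}{T-(v)_{x,r}}\right\}
$$
multiplied by a cutoff function equal to $1$ in $B_{r/2}(x)$. By the Poincar\'e
inequality, the integral of $f'(v)$ over $B_{r/2}(x)\cap\{v\ge T\}$ is at most
$C\eps^2r^{n-2}$. On $\{v<T\}$ we have $f'(v)\le\eps r^{-2}$.

Thus, \eqref{decay} applies after scaling, and $D_v(x,\theta r)\le D_v(x,r)/16$. Moreover,
$$
|(v)_{x,\theta r}-(v)_{x,r}|\le CD_v(x,r)^{1/2}\le\tfrac12\big(T-(v)_{x,r}\big).
$$
Hence $T>(v)_{x,\theta r}$ and~\eqref{ind} holds with $\theta r$ in place of $r$. By
iteration, we conclude that~\eqref{ind} implies $v(x)\le T$.

Finally, let $L:=u(x_0)$. Since $u$ is superharmonic, we have $u\ge L-o(1)$ near $x_0$
and $(u)_{x_0,r}\le L$. Therefore $r^{-n}\int_{B_r(x_0)}|u-L|\to0$ as $r\to0$.
By~\eqref{H3} applied to $u_k-L$, for any $x\in B_r(x_0)$,
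$$
D_{u_k}(x,r)^{1/2}+|(u_k)_{x,r}-L|\le Cr^{-n}\int_{B_{4r}(x_0)}|u_k-L| .
$$
So, if $r$ is small and then $k$ is large, $u_k$ satisfies~\eqref{ind} at every
$x\in B_r(x_0)$.
\end{proof}

From now on, $u_k$ is the sequence given by Lemma~\ref{approx}. By Lemma~\ref{epsreg},
\begin{equation}\label{Sigma}
\Sigma=\{x\in\Omega:\ u^*(x)=+\infty\}.
\end{equation}
Since $u_k(x)\ge(u_k)_{x,r}$, it follows that
\begin{equation}\label{blow}
u_k(x)\to+\infty\qquad\mbox{for any }x\in\Sigma .
\end{equation}

We can now prove Theorem~\ref{T3}. By~\eqref{gain}, along a subsequence,
$|D^2u_k|^{1+\delta}$ converges in $L^2_{loc}$ to a function $Z\in H^1_{loc}(\Omega)$, and
$$
0\le-\Delta u^*\le\sqrt n\,Z^{1/(1+\delta)} .
$$
Let $n-6-4\delta<d<n-2$. By~\cite[Section 2.4.3]{EG}, outside a set of zero
$\mathcal H^d$ measure we have $r^{-d}\int_{B_r(x)}|\nabla Z|^2\to0$ as $r\to0$. At such a
point, the Poincar\'e inequality on dyadic balls gives $(Z)_{x,r}=O(r^{-(n-2-d)/2})$.
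Hence, by Jensen's inequality,
$$
\int_{B_r(x)}-\Delta u^*=O(r^{n-\beta}),\qquad\mbox{where }
\beta:=\frac{n-2-d}{2(1+\delta)}<2 .
$$
The derivative of the mean of $u^*$ on $\partial B_r(x)$ is then $O(r^{1-\beta})$, which
is integrable at zero. Thus $u^*(x)<\infty$, and $x\notin\Sigma$ by~\eqref{Sigma}. This
shows that $\mathcal H^d(\Sigma)=0$, and Theorem~\ref{T3} follows. \qed

\section{Dimension ten and proof of Theorem \ref{T4}}

In this section $n=10$. We write $r=|x|=e^s$, and $\Delta_\omega$ denotes the Laplacian on
the unit sphere. We use the test function of~\cite{CFRS}, for which this dimension is
critical. The plan is to show that the stability inequality is strict at any scale where
a second singular point is seen, and that this cannot happen often.

Given an admissible solution $u$ in $B_R$, we set $c:=x\cdot\nabla u$ and $\xi:=r^{-4}c$.
We have
$$
\Delta c+Vc=2\Delta u,\qquad 2c\,\Delta u=\dv(2c\nabla u-q^2x)+8q^2 .
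$$
The first identity gives, away from the origin,
\begin{equation}\label{wave}
-\Delta\xi-V\xi=2r^{-6}\big(3u_{ss}-\Delta_\omega u\big).
\end{equation}
Let $\zeta=\zeta(r)$ be Lipschitz, constant near $0$, and with compact support in $B_R$.
Integrating by parts with both identities, we find
\begin{equation}\label{ident}
Q(\xi\zeta)=\int r^{-10}\Big[c^2(r\zeta')^2-2r\zeta\zeta'\big(2c^2+r^2q^2\big)\Big].
\end{equation}

As a first consequence, we recover the bound behind the BMO estimate of~\cite{PZZ}:
\begin{equation}\label{BMO}
D_u(\rho)\le C_*D_u(R)\qquad\mbox{for any }\rho\le R ,
\end{equation}
with $C_*$ universal. Indeed, for $\rho\le R/4$, we take $\zeta=1/2$ in $[0,\rho]$, affine
in $s$ in $[\rho,2\rho]$, equal to $1$ in $[2\rho,R/2]$, and a standard cutoff in $[R/2,R]$.
For $\rho<r<2\rho$, the bracket in~\eqref{ident} is at most $-r^2q^2/2$. Since $Q\ge0$, we get
$$
\int_{B_{2\rho}\setminus B_\rho}r^{-8}q^2\le CD_u(R),
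$$
and~\eqref{BMO} follows by summing over dyadic annuli.

We denote by $Q(\cdot,\cdot)$ the bilinear form associated with $Q$, and by $\xi^\pm$ the
positive and negative parts of~$\xi$. In the annulus $A_\rho:=\{\rho/2<|x|<4\rho\}$ we
measure the defect
$$
d(u,\rho):=\sup\Big\{|Q(\xi^\pm,\psi)|:\ \psi\in C_c^\infty(A_\rho),\
\int|\nabla\psi|^2\le1\Big\},
$$
where both signs are allowed. This quantity scales like $D_u(\rho)^{1/2}$.

\begin{lemma}\label{gap}
For any $\kappa>0$ there are $d_0,C_1>0$ with the following property. Let $v$ be an
admissible solution in $B_8$ with
$$
D_v(8)\le1,\qquad D_v(1)\ge\kappa,\qquad d(v,1)\le d_0 .
$$
Then, $v\le(v)_8+C_1$ in $\{1\le|x|\le2\}$.
\end{lemma}

\begin{proof}
Otherwise, there are admissible solutions $v_j$, with nonlinearities $f_j$ and zero
average in $B_8$, which satisfy the first two conditions, and such that $d(v_j,1)\to0$
and $v_j(z_j)\to\infty$ for some points $z_j\to z$ with $1\le|z|\le2$. We may suppose that
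$v_j\to v$ in $H^2_{loc}(B_8)$. Then $v$ is superharmonic and $D_v(1)\ge\kappa$. Let
$\xi_j$ and $\xi$ be associated with $v_j$ and $v$.

If $\psi\in C^\infty_c(A_1)$ is nonnegative, then, since $f_j'\ge0$,
$$
\int\nabla\xi_j^\pm\cdot\nabla\psi\ge Q_j(\xi_j^\pm,\psi)\to0 ,
$$
where $Q_j$ is the form associated with $v_j$. Thus, $\xi^+$ and $\xi^-$ are nonnegative
superharmonic functions in $A_1$, and their product vanishes. By the strong maximum
principle, either $v_s=0$ in $A_1$, or $v_s$ has a fixed sign and
\begin{equation}\label{mono}
|v_s|\ge c_0>0\qquad\mbox{in }A':=\{3/4<|x|<3\}.
\end{equation}

In the first case, the spherical means of $v$ are constant for $1/2<r<4$, so the
superharmonic function $v$ is harmonic in $B_4$. Then $x\cdot\nabla v$ vanishes in $B_4$
by analyticity, and $v$ is constant there. This contradicts $D_v(1)\ge\kappa$. Hence
\eqref{mono} holds.

By~\eqref{wave}, we also have $\Delta_\omega v=3v_{ss}$ in $A_1$. Given a smooth function
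$\phi(s)$ with compact support in $(-\log2,\log4)$, we set
$v_\phi(\omega):=\int v(e^s\omega)\phi(s)\,ds$. Then $\Delta_\omega v_\phi=3v_{\phi''}$.
By iteration, all the powers of $\Delta_\omega$ applied to $v_\phi$ are in $L^2$, and so
$v_\phi$ is bounded. Since $v$ is monotone along the rays of $A'$, it follows that the
essential supremum $T_0$ of $v$ in $\{0.9<|x|<2.1\}$ is finite. In particular,
$v(z)\le T_0$.

By~\eqref{mono}, there is $T>T_0$ such that $A'\cap\{v>T\}$ has positive measure. So the
measure of $A'\cap\{v_j>T\}$ is bounded away from zero for large $j$. On the other hand,
by convexity and stability,
$$
f_j'(T)\,\big|A'\cap\{v_j>T\}\big|\le\int_{B_4}f_j'(v_j)\le C .
$$
Thus $f_j'(T)$ is bounded. By Lemma~\ref{epsreg}, $v_j\le T$ near $z$ for large $j$, which
is a contradiction.
\end{proof}

Now we prove Theorem~\ref{T4}. Let $K\subset\Omega$ be compact, let $R>0$ be smaller than
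its distance from $\partial\Omega$, and set $\rho_i:=2^{-i}R$. For $x\in\Sigma\cap K$, we
say that the index $i$ is \emph{occupied} if $\Sigma$ meets $\{\rho_i\le|\cdot-x|\le2\rho_i\}$.
We denote by $I(x,j)$ the set of the occupied indices in $\{3,\dots,j\}$.

We take $x$ as the origin and we set
$$
b_i:=\sup_{\rho\le\rho_i}D_{u^*}(\rho).
$$
This sequence is nonincreasing. It is positive, because $-\Delta u^*\ge\lambda^*f(0)>0$.
Since $u_k\to u^*$ in $H^1_{loc}$, estimate~\eqref{BMO} holds for $u^*$, and so
$b_i\le C_*D_{u^*}(\rho_i)$. In particular, $b_0$ is bounded uniformly in $x$. We claim that
\begin{equation}\label{count}
\#I(x,j)\le C\Big(1+\log\frac{b_0}{b_j}\Big).
\end{equation}

We call $i\ge3$ \emph{steady} if $b_i\ge b_{i-3}/2$. The number of the indices up to $j$
which are not steady is at most $3\log_2(b_0/b_j)$, so we only have to count those that are
occupied and steady. For such an index and for large $k$, the function
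$u_k(\rho_i\,\cdot)/\sqrt{2b_{i-3}}$ satisfies the first two conditions of Lemma~\ref{gap},
with $\kappa=1/(8C_*)$. By~\eqref{blow}, it violates the conclusion of that lemma. Therefore
\begin{equation}\label{defect}
d(u_k,\rho_i)^2\ge d_0^2\,b_i\qquad\mbox{for large }k .
\end{equation}

Let $3\le i_1<\dots<i_m\le j$ be occupied and steady, with $i_{l+1}\ge i_l+4$, and let
$\eps\in(0,1)$. We choose $\zeta$ equal to $(1+\eps)^l$ in $A_{\rho_{i_l}}$. For $l<m$, it
passes linearly from $(1+\eps)^l$ to $(1+\eps)^{l+1}$ as $r$ decreases from $\rho_{i_l}/2$
to $\rho_{i_l}/4$. It is cut off in $[R/2,R]$, and it is locally constant elsewhere.

We apply~\eqref{ident} to $u_k$. On the one hand,
$$
Q(\xi\zeta)\le CD_{u_k}(R)+C\eps\sum_{l=1}^m(1+\eps)^{2l}D_{u_k}(\rho_{i_l}).
$$
On the other hand, $Q(\xi\zeta)=Q(\xi^+\zeta)+Q(\xi^-\zeta)$, and by stability
$$
Q(\xi^\pm\zeta)\ge2Q(\xi^\pm\zeta,\psi)-Q(\psi)\ge2Q(\xi^\pm\zeta,\psi)-\int|\nabla\psi|^2
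$$
for any test function $\psi$. We optimize among the functions $\psi$ supported in the
disjoint annuli $A_{\rho_{i_l}}$, in each of which $\zeta$ is constant. This gives
$$
Q(\xi\zeta)\ge\sum_{l=1}^m(1+\eps)^{2l}\,d(u_k,\rho_{i_l})^2 .
$$
We use~\eqref{defect}, let $k\to\infty$, and fix $\eps$ so small that $C\eps\le d_0^2/2$.
We obtain
$$
(1+\eps)^{2m}\,b_j\le\sum_{l=1}^m(1+\eps)^{2l}\,b_{i_l}\le Cb_0 .
$$
Since at least one quarter of the occupied and steady indices can be selected in this way,
\eqref{count} is proved.

By the Poincar\'e inequality, $|(u^*)_{\rho_{j+1}}-(u^*)_{\rho_j}|\le C\sqrt{b_j}$. Hence,
by~\eqref{Sigma}, the series $\sum_j\sqrt{b_j}$ diverges, and so $b_j\ge j^{-3}$ for
infinitely many $j$. In view of~\eqref{count}, there is a constant $C_K$, independent of
$x$, such that every point of $\Sigma\cap K$ belongs to infinitely many of the sets
$$
\Sigma_j:=\{x\in\Sigma\cap K:\ \#I(x,j)\le C_K\log j\}.
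$$

It remains to cover $\Sigma_j$. There are at most $(j+1)^{C_K\log j}$ possibilities for
the set $I=I(x,j)$. We fix one of them, and we cover the corresponding part of $\Sigma_j$
by closed balls of radius $2\rho_i$ centered on it, for $i=3,\dots,j$ in turn. If
$i\notin I$, the portion of $\Sigma$ in each of these balls lies in the concentric ball of
radius $2\rho_{i+1}$, and so no new ball is needed. If $i\in I$, the number of balls is
multiplied at most by a dimensional constant.

Therefore $\Sigma_j$ is covered by at most $\exp(C_K'\log^2j)$ balls of radius $2\rho_j$,
for some constant $C_K'$. For any $d>0$,
$$
\sum_j\exp(C_K'\log^2j)\,\rho_j^d<\infty ,
$$
and so $\mathcal H^d(\Sigma\cap K)=0$. This concludes the proof of Theorem~\ref{T4}. \qed

\begin{thebibliography}{CFRS}

\bibitem[BM]{BM} H. Bray, P. Miao, \emph{On the capacity of surfaces in manifolds with
nonnegative scalar curvature}, Invent. Math. 172 (2008).

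\bibitem[Br]{Br} H. Brezis, \emph{Is there failure of the inverse function theorem?}, in
Morse theory, minimax theory and their applications to nonlinear differential equations,
Int. Press, 2003.

\bibitem[BV]{BV} H. Brezis, J.L. V\'azquez, \emph{Blow-up solutions of some nonlinear
elliptic problems}, Rev. Mat. Univ. Complut. Madrid 10 (1997).

\bibitem[Ca]{Ca} X. Cabr\'e, \emph{Regularity of minimizers of semilinear elliptic problems
up to dimension 4}, Comm. Pure Appl. Math. 63 (2010).

\bibitem[CC]{CC} X. Cabr\'e, A. Capella, \emph{Regularity of radial minimizers and extremal
solutions of semilinear elliptic equations}, J. Funct. Anal. 238 (2006).

\bibitem[CFRS]{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, J. Serra, \emph{Stable solutions
to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. 224 (2020).

\bibitem[CR]{CR} M.G. Crandall, P.H. Rabinowitz, \emph{Some continuation and variational
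methods for positive solutions of nonlinear elliptic eigenvalue problems}, Arch. Rational
Mech. Anal. 58 (1975).

\bibitem[DP]{DP} S. Dipierro, A. Pinamonti, \emph{A geometric inequality and a symmetry
result for elliptic systems involving the fractional Laplacian}, J. Differential Equations
255 (2013).

\bibitem[Du]{Du} L. Dupaigne, \emph{Stable solutions of elliptic partial differential
equations}, Chapman \& Hall/CRC, 2011.

\bibitem[EG]{EG} L.C. Evans, R.F. Gariepy, \emph{Measure theory and fine properties of
functions}, CRC Press, 1992.

\bibitem[FSV]{FSV} A. Farina, B. Sciunzi, E. Valdinoci, \emph{Bernstein and De Giorgi type
problems: new results via a geometric approach}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 7 (2008).

\bibitem[FF]{FF} A. Figalli, F. Franceschini, \emph{Stable semilinear elliptic equations:
$\eps$-regularity \`a la Brezis and dimensional bounds for the singular set},
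arXiv:2606.21546.

\bibitem[Gi]{Gi} E. Giusti, \emph{Direct methods in the calculus of variations}, World
Scientific, 2003.

\bibitem[HZZ]{HZZ} L.-H. Huang, Y. Zhou, W. Zou, \emph{Interior regularity for stable
solutions of semilinear elliptic equations with sign-changing nonlinearities},
arXiv:2610.21641.

\bibitem[JS]{JS} D. Jerison, O. Savin, \emph{Some remarks on stability of cones for the
one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015).

\bibitem[Ma]{Ma} V. Maz'ya, \emph{Sobolev spaces}, Springer, 2011.

\bibitem[MS]{MS} J.H. Michael, L.M. Simon, \emph{Sobolev and mean-value inequalities on
generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).

\bibitem[Ne]{Ne} G. Nedev, \emph{Regularity of the extremal solution of semilinear elliptic
equations}, C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000).

\bibitem[PZZ]{PZZ} F. Peng, Y.R.-Y. Zhang, Y. Zhou, \emph{Optimal regularity and the
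Liouville property for stable solutions to semilinear elliptic equations in $\R^n$ with
$n\ge10$}, Anal. PDE 17 (2024).

\bibitem[SSY]{SSY} R. Schoen, L. Simon, S.-T. Yau, \emph{Curvature estimates for minimal
hypersurfaces}, Acta Math. 134 (1975).

\bibitem[SZ]{SZ} P. Sternberg, K. Zumbrun, \emph{Connectivity of phase boundaries in
strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998).

\bibitem[Vi]{Vi} S. Villegas, \emph{Boundedness of extremal solutions in dimension 4},
Adv. Math. 235 (2013).

\bibitem[Wa]{Wa} K. Wang, \emph{Partial regularity of stable solutions to the Emden
equation}, Calc. Var. Partial Differential Equations 44 (2012).

\end{thebibliography}

\end{document}
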